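\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{pf}{\noindent{\bf Proof:}}{$\Box$\medskip}
\def\C{\mathcal C}
\def\D{\mathcal D}
\def\E{\mathcal E}
\def\M{\mathcal M}
\def\LL{\mathcal L}
\def\T{\mathcal T}
\def\g{\mathfrak g}
\def\m{\mathfrak m}
\def\sh{\operatorname{sh}}
\def\hgt{\operatorname{ht}}
\def\ad{\operatorname{ad}}
\def\ev{\operatorname{ev}}
\def\mult{\operatorname{mult}}

\begin{document}

\begin{center}
{\large\bf Macdonald Polynomials and Quantum Zonal Spherical Functions for Kac--Moody Algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Macdonald polynomials are constructed for every symmetrizable Kac--Moody root system, as the Weyl group invariant eigenfunctions of an explicit difference operator of infinite order. They are self-dual, and they specialize to Weyl--Kac characters, affine Jacobi polynomials, and spherical functions of $p$-adic Kac--Moody groups. The zonal spherical functions of every standard quantum symmetric Kac--Moody pair are shown to be eigenfunctions of an operator of the same form. When the rank one subpairs are of finite type with reduced restricted roots, these functions are identified with the new polynomials.
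\end{abstract}

\centerline{INTRODUCTION}
\bigskip

The polynomials $P_\lambda(q,t)$ which Macdonald [M] attached to a finite root system tie together three theories of spherical functions. The limit $q\to1$ gives those of compact symmetric spaces, and the limit $q\to0$ gives those of $p$-adic groups. Koornwinder and Macdonald asked whether quantum symmetric spaces account for values of $q$ in between. After work of Noumi [N] and others in classical types, Letzter [L2] proved this for all standard quantum symmetric pairs with reduced restricted root system. The remaining pairs of finite type have recently been studied by Schl\"osser [Sc] and Han [H].

Each of the three theories has a Kac--Moody counterpart. Etingof and Kirillov [EK] introduced Jacobi polynomials for affine root systems. Spherical functions of $p$-adic Kac--Moody groups were computed in [BKP] and [BGR]. Kolb [Ko] constructed quantum symmetric pairs for all symmetrizable Kac--Moody algebras. The family which should connect these theories, however, appears to be available only in type $A_n^{(1)}$, through the traces of [EK] and the series of Shiraishi [Sh]. We also know of no computation of the zonal spherical functions of Kolb's pairs, even for the $q$-Onsager algebra. The usual methods do not carry over. There is no finite symmetrization over the Weyl group, there are no minuscule weights, and the quantized enveloping algebra has almost no center.

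This paper solves both problems. Given two power series $\Delta,\Delta^*$ on the torus, put $\Omega=\Delta/\Delta^*$ and
$$\D=\Delta\cdot\prod_{0<r<1}\Omega_{(r)}\cdot G\cdot(\Delta^*)^{-1}.$$
Here $G$ is a Gaussian in the weights, the product runs over rational numbers in increasing order, and $\Omega_{(r)}$ is a copy of $\Omega$ placed along the line of slope $r$ in the algebra of $q$-difference operators. Our first result is that $\D$ preserves Weyl group invariants whenever $\Delta$ and $\Delta^*$ are Macdonald's products over the real roots, multiplied by invariant series $\m$ and $\m^*$ (Theorem 2.3). Its invariant eigenfunctions $P_\lambda$ are then defined for every symmetrizable root system, with $t$ as a free parameter. Like characters, they are infinite series; we follow [EK] in calling them polynomials. They satisfy Macdonald's duality, agree with his polynomials in finite type, and have the two expected limits (Theorems 3.1, 3.2 and 3.4).

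Our second result is that an operator of this form is a radial component for every quantum symmetric Kac--Moody pair with standard parameters (Theorem 5.3). Suppose that the rank one subpairs are those considered in [L2]. Then the zonal spherical functions are the $P_\lambda$, with $t$ given by the multiplicities of the restricted roots (Theorem 6.3). In affine type this determines them explicitly, up to a factor which depends only on the level (Corollary 6.4). In finite type it recovers the theorem of [L2] from its rank one case, with no special treatment of exceptional pairs.

Several earlier ideas enter the proofs. Operators with Gaussian eigenvalues are familiar from Cherednik's action of the modular group [C], and one was proposed for Shiraishi's series in [LNS]. Factorization by slopes is taken from Kontsevich and Soibelman [KS]. It occurs in Macdonald theory and quantum $K$-theory in [GM] and [OS]. Duality in the form used here is known in type $A$ [NS] and for traces of intertwiners [EV]. Formal spherical functions on Verma modules are studied in the classical case in [SR]. The element $\Upsilon$ of Section 4 is Letzter's graded spherical vector [L2, Section 5], and its recursion is that of the quasi $K$-matrix of [BW] and [BK]. Proposition 4.4 is a boundary analog of the equation of [ABRR]. The braided formalism goes back to [Ma]; see [KY] for its use with symmetric pairs. The rank one reduction in Section 6 is modeled on [L2, Section 6].

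We should also say what is not proved. All series are formal. The factors $\m,\m^*$ belonging to a symmetric pair are computable degree by degree, but we give no closed form for them. They play the role of the imaginary root factor in the Weyl--Kac formula and of the correction factor in [BKP] and [BGR]. When a rank one subpair is nonreduced or of infinite type, Theorem 5.3 holds, but we do not evaluate $\Delta$ and $\Delta^*$. Finally, we do not compare our polynomials in type $A_n^{(1)}$ with the $q$-deformations of [EK] and [Sh].

The paper is arranged as follows. Section 1 defines $\D$. Section 2 characterizes it by a symmetry and a support condition and proves its Weyl group invariance. Section 3 constructs the $P_\lambda$ and computes their specializations. Section 4 expresses spherical vectors in terms of $\Upsilon$. Section 5 verifies the symmetry and the support condition for quantum symmetric pairs, and Section 6 identifies the zonal spherical functions. An appendix lists the parameters.

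\section{Background and Notation}

Let $\C$ be an algebraic closure of $\mathbb C(q)$, with a compatible choice of rational powers of $q$. Let $E$ be a finite dimensional rational vector space with a nondegenerate symmetric form $(\ ,\ )$, and let $\alpha_i$, $i\in I$, be linearly independent vectors in $E$. Set $Q^+=\sum\mathbb N\alpha_i$, and write $\mu\le\lambda$ if $\lambda-\mu\in Q^+$. For $\beta=\sum\beta_i\alpha_i$ and a family $h=(h_i)$, put $\hgt\beta=\sum\beta_i$ and $h^\beta=\prod h_i^{\beta_i}$. Set $q_\alpha=q^{(\alpha,\alpha)/2}$ and $q_i=q_{\alpha_i}$. Fix a homomorphism $\varrho:E\to\C^\times$ and put $t_i=\varrho(\alpha_i)$.

Let $\E$ be the space of series $\sum c_\mu z^\mu$ supported in a finite union of sets $\lambda-Q^+$. Define operators on $\E$ by
$$x^\beta z^\mu=z^{\mu-\beta},\qquad y^\gamma z^\mu=q^{-(\gamma,\mu)}\varrho(\gamma)^{-1}z^\mu,\qquad Gz^\mu=G(\mu)z^\mu,$$
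where $G(\mu)=q^{(\mu,\mu)/2}\varrho(\mu)$. Write $x_i=x^{\alpha_i}$ and $y_i=y^{\alpha_i}$, and let $y(\mu)$ be the family of eigenvalues of the $y_i$ on $z^\mu$. The monomials $[\beta,\gamma]=q^{(\beta,\gamma)/2}x^\beta y^\gamma$ satisfy
\begin{equation}\label{torus}
[\beta,\gamma][\beta',\gamma']=q^{((\gamma,\beta')-(\beta,\gamma'))/2}[\beta+\beta',\gamma+\gamma'].
\end{equation}
Let $\T$ be the algebra of all formal sums of the $[\beta,\gamma]$ with $\beta,\gamma\in Q^+$. Writing $x$ to the left of $y$ identifies $\T$ with $\C[[x,y]]$ as a vector space. An element with finitely many terms for each $\beta$ acts on $\E$. By (\ref{torus}), the rules
$$\sh[\beta,\gamma]=[\beta,\beta+\gamma],\qquad \sh'[\beta,\gamma]=[\beta+\gamma,\gamma],\qquad[\beta,\gamma]^\sharp=[\gamma,\beta]$$
define two endomorphisms and an anti-involution of $\T$. Note that $\sh$ is conjugation by $G$, and that $\sharp$ exchanges the variables $x$ and $y$ of a power series.

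For $g=\sum g_\beta x^\beta$ and $r=b/a$ in lowest terms with $a>0$, set $g_{(r)}=\sum g_\beta[a\beta,b\beta]$. Products indexed by rational numbers are ordered so that the index increases from left to right. A {\it weight pair} is a pair $\Delta,\Delta^*\in\C[[x]]$ with constant terms $1$. Given one, put $\Omega=\Delta/\Delta^*$ and
\begin{equation}\label{def}
n=\Delta\prod_{0<r<1}\Omega_{(r)}\cdot\sh(\Delta^*)^{-1},\qquad \D=nG,\qquad F=\Delta\prod_{0<r<\infty}\Omega_{(r)}.
\end{equation}
Only finitely many factors contribute in each degree. Call an element of $\T$ {\it subdiagonal} if it involves only $[\beta,\gamma]$ with $\gamma\le\beta$. The element $n$ is subdiagonal, so $\D$ acts on $\E$.

We say that the $\alpha_i$ form a {\it root basis} if $(\alpha_i,\alpha_i)>0$ and the numbers $\langle\alpha_j,\alpha_i^\vee\rangle=2(\alpha_j,\alpha_i)/(\alpha_i,\alpha_i)$ form a generalized Cartan matrix. In this case let $W$ be the Weyl group, $w_i$ the simple reflections, $R^+$ the set of positive {\it real} roots, and $P^+\subset E$ the set of dominant integral weights. We then assume that $t_i=t_j$ whenever $\alpha_j\in W\alpha_i$, and we put $t_{w\alpha_i}=t_i$.

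A series is $w_i$ invariant if its coefficients are, and if $\langle\mu,\alpha_i^\vee\rangle\in\mathbb Z$ on its support. Call $\sum_{j\ne i}\beta_j$ the {\it $i$-degree} of $z^{\lambda-\beta}$. This degree is preserved by $w_i$. Hence each component of fixed $i$-degree of a $w_i$ invariant series in $z^\lambda\C[[x]]$ is a finite sum. Write $\mathcal S_i$ for the space of finite $w_i$ invariant sums. The $W$ invariant series form a subspace $\E^W$, which has the orbit sums $m_\lambda$, $\lambda\in P^+$, as a topological basis.

With $(a;q)_k=\prod_{j=0}^{k-1}(1-aq^j)$, set
$$\Delta_\alpha=\frac{(q_\alpha x^\alpha;q_\alpha)_\infty}{(q_\alpha x^\alpha/t_\alpha;q_\alpha)_\infty},\qquad
\Delta^*_\alpha=\frac{(t_\alpha x^\alpha;q_\alpha)_\infty}{(x^\alpha;q_\alpha)_\infty},$$
both expanded by the $q$-binomial theorem. A {\it Macdonald pair} is a weight pair of the form
\begin{equation}\label{pair}
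\Delta=\m\prod_{\alpha\in R^+}\Delta_\alpha,\qquad\Delta^*=\m^*\prod_{\alpha\in R^+}\Delta^*_\alpha,
\end{equation}
where $\m,\m^*\in\C[[x]]$ are $W$ invariant. The choice $\m=\m^*=1$ is always allowed.

\section{Ordered Products and Weyl Group Invariance}

In this section we characterize the series $F$, compute it in rank one, and deduce that $\D$ preserves invariants. The first lemma does not require a root basis.

\begin{lemma}\label{char}
(i) For any weight pair, $F=n\sh(F)$ and $\Delta^{-1}F$ is fixed by $\sharp$.

(ii) Conversely, let $F\in\T$ satisfy $F(0,y)=1$, and put $\Delta=F(x,0)$. Suppose that $\Delta^{-1}F$ is fixed by $\sharp$ and that $n=F\sh(F)^{-1}$ is subdiagonal. Define $\Delta^*$ by requiring that $\sh(\Delta^*)^{-1}$ be the sum of the terms $[\beta,\beta]$ of $n$. Then $n$ and $F$ are given by (\ref{def}).
\end{lemma}

\begin{pf}
Part (i) follows from $\sh(g_{(r)})=g_{(r+1)}$ and $g_{(r)}^\sharp=g_{(1/r)}$.

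For (ii), call $\hgt\gamma/\hgt\beta$ the slope of $[\beta,\gamma]\ne1$. The monomials with slope in a given interval span a subalgebra. By induction on the degree, each element with constant term $1$ is therefore uniquely an ordered product of factors of the form $1+(\text{terms of slope }r)$.

Write $F=\prod_{0\le r<\infty}F^r$ and $n=\prod_{0\le r\le1}n^r$ in this way. Then $F^0=\Delta$ and $n^1=\sh(\Delta^*)^{-1}$. As $\sh$ adds $1$ to slopes, the identity $F=n\sh(F)$ gives
$$F^r=n^r\quad(r<1),\qquad F^1=n^1\sh(\Delta)=\Omega_{(1)},\qquad F^{r+1}=\sh(F^r)\quad(r>0).$$
The symmetry gives $F^{1/r}=(F^r)^\sharp$ for $r>0$. Every positive rational is reached from $1$ by the moves $r\mapsto r+1$ and $r\mapsto1/r$. Hence $F^r=\Omega_{(r)}$ for all $r>0$.
\end{pf}

Write $F=\sum x^\beta F_\beta(y)$ and $n=\sum x^\beta n_\beta(y)$. The identity $F=n\sh(F)$ reads
\begin{equation}\label{rec}
F_\beta(y)=\sum_{0\le\gamma\le\beta}n_{\beta-\gamma}\big((q^{(\alpha_i,\gamma)}y_i)_i\big)\,q^{(\gamma,\gamma)/2}y^\gamma F_\gamma(y).
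\end{equation}
Thus each $F_\beta$ is rational, and its denominator is a product of factors $1-q^{(\gamma,\gamma)/2}y^\gamma$.

For the rest of this section and in the next, the $\alpha_i$ form a root basis. Let $n_i,\D_i,F_i,\Omega_i$ be the elements attached to the weight pair $(\Delta_{\alpha_i},\Delta^*_{\alpha_i})$. With $i$ fixed, put
$$A_r=\Delta_{\alpha_i}\prod_{0<r'<r}(\Omega_i)_{(r')}.$$

\begin{lemma}\label{rankone}
(i) We have
$$F_i=\sum_{k\ge0}x_i^k\,\frac{(t_i;q_i)_k(t_iy_i;q_i)_k}{(q_i;q_i)_k(q_iy_i;q_i)_k}\,(q_i/t_i)^k.$$

(ii) We have $n_i(x_i,t_i^{-1})=1$, and $\D_i$ maps $\mathcal S_i$ onto itself.

(iii) If $g$ is a finite $w_i$ invariant combination of the $x^\beta$ and $r>0$, then $A_rg_{(r)}A_r^{-1}$ preserves $\mathcal S_i$.
\end{lemma}

\begin{pf}
Write $\alpha,t,x,y$ for $\alpha_i,t_i,x_i,y_i$. Let $\Phi=\sum x^k\Phi_k(y)$ be the right side of (i), and put $n=\Phi\sh(\Phi)^{-1}$. The $q$-binomial theorem gives $\Phi(x,0)=\Delta_\alpha$ and $\Phi(x,\infty)=\Delta_\alpha^*$. Heine's transformation [GR, (III.2)] says that $f=\Delta_\alpha^{-1}\Phi$ is fixed by $\sharp$.

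Put $\omega=\alpha/2$, adjoin $x^{\pm\omega}$ and $y^{\pm\omega}$, and set
$$Z=x^\omega+x^{-\omega},\qquad Y=y^\omega+y^{-\omega},\qquad D=\frac{1-x/t}{1-x}\,y^{-\omega}+\frac{1-tx}{1-x}\,y^\omega.$$
Then $D$ is Macdonald's operator of rank one. So the algebra $\mathcal H$ generated by $Z$ and $D$ preserves $\mathcal S_i$. We have $D\Phi=\Phi Y$, since this amounts to
$$(q_i^{-k}-1)(1-q_i^ky)\Phi_k=(q_i^{1-k}/t-1)(1-tq_i^{k-1}y)\Phi_{k-1}.$$
Let $p=q^{(\omega,\omega)/2}$. By (\ref{torus}), every $D'$ of the form $u(x)y^{-\omega}+u'(x)y^\omega$ satisfies
\begin{equation}\label{skein}
(p^2-p^{-2})\sh'(D')=pD'Z-p^{-1}ZD'.
\end{equation}
As $\sh'(Z)=Z$, it follows that $\sh'(\mathcal H)\subseteq\mathcal H$.

Take $D'=\Delta_\alpha^{-1}D\Delta_\alpha$. Applying $\sharp$ to $D'f=fY$ shows that $(D')^\sharp=\Phi^{-1}Z\Phi$. Consider the endomorphism
$$\Xi(T)=n\sh(T)n^{-1}=\Phi\sh(\Phi^{-1}T\Phi)\Phi^{-1}.$$
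It fixes $D$. Apply $\sharp$ to (\ref{skein}) and conjugate by $\Phi$. The result is $(p^2-p^{-2})\Xi(Z)=pDZ-p^{-1}ZD$. Hence $\Xi(Z)=\sh'(D)$ and $\Xi(\mathcal H)\subseteq\mathcal H$.

The identity $n\sh(Z)=\sh'(D)n$ can be written as
$$n\,(1+[\alpha,\alpha])=\Big(\frac{1-x/t}{1-x}+\frac{1-tx}{1-x}[\alpha,\alpha]\Big)[\omega,\omega]^{-1}n\,[\omega,\omega].$$
The conjugation multiplies $[j\alpha,k\alpha]$ by $q_i^{k-j}$. So if $n_{jk}$ is the coefficient of this monomial in $n$, then $(1-q_i^{k-j})n_{jk}$ is a combination of the $n_{j'k'}$ with $j'<j$ and $k'-j'\ge k-j$. By induction on $j$, the element $n$ is subdiagonal. Divide (\ref{rec}) for $\Phi$ by $y^\beta$ and let $y\to\infty$. This shows that the diagonal part of $n$ is $\sh(\Delta^*_\alpha)^{-1}$. Lemma \ref{char} now gives (i) and $n=n_i$.

If $t$ is not a power of $q_i$, then $\Phi(x,t^{-1})=1$, and (\ref{rec}) gives $n(x,t^{-1})=1$. The coefficients of $n$ are Laurent polynomials in $t$, so this holds for all $t$. The space $\mathcal S_i$ is spanned by the $Z^kz^\mu$ with $(\mu,\alpha)=0$, and
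$$\D_iZ^kz^\mu=G(\mu)\,\Xi(Z)^kz^\mu\in\mathcal S_i.$$
As $\D_i$ is triangular with nonzero diagonal entries, (ii) follows.

Put $C_r=A_rZ_{(r)}A_r^{-1}$. We have $A_1=n\sh(\Delta_\alpha^*)$, $A_{r+1}=n\sh(A_r)$, and $A_{r/(1+r)}=\sh'(A_r)$. Therefore
$$C_1=\Xi(Z),\qquad C_{r+1}=\Xi(C_r),\qquad C_{r/(1+r)}=\sh'(C_r).$$
By the Euclidean algorithm, $C_r\in\mathcal H$ for all $r>0$. Now $g$ is a polynomial in $Z$ whose coefficients are combinations of $x^\beta$ with $(\beta,\alpha)=0$. For such $\beta$, the operator $(x^\beta)_{(r)}$ commutes with $A_r$ and preserves $\mathcal S_i$. This proves (iii).
\end{pf}

\begin{theorem}\label{inv}
For every Macdonald pair, the operator $\D$ preserves $\E^W$.
\end{theorem}

\begin{pf}
Fix $i$. Since $w_i$ permutes $R^+\setminus\{\alpha_i\}$, the series $k=\Delta/\Delta_{\alpha_i}$ and $k^*=\Delta^*/\Delta^*_{\alpha_i}$ are $w_i$ invariant. So is $g=k/k^*$, and its component of $i$-degree zero is $1$. We have $\Omega_{(r)}=g_{(r)}(\Omega_i)_{(r)}$. Moving the rank one factors to the right gives
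$$\D=k\cdot\prod_{0<r<1}\big(A_rg_{(r)}A_r^{-1}\big)\cdot\D_i\cdot(k^*)^{-1}.$$
Up to $i$-degree $d$, only the finitely many $r$ with denominator at most $d$ contribute, and $g,k,(k^*)^{-1}$ are finite sums. By Lemma \ref{rankone}, each factor preserves $w_i$ invariance.
\end{pf}

\section{Macdonald Polynomials}

We now diagonalize $\D$ and compare its eigenfunctions with known families. Assume that
\begin{equation}\label{generic}
q^r\varrho(\beta)\ne1\quad\text{for all rational }r\ge0\text{ and all nonzero }\beta\in Q^+.
\end{equation}
This holds for generic $t_i$. It also holds when $t_i=q_i^{k_i}$ with $k_i>0$ rational.

\begin{theorem}\label{exist}
Fix a Macdonald pair. For each $\lambda\in P^+$ there is a unique series
$$P_\lambda=m_\lambda+\sum_{\mu\in P^+,\ \mu<\lambda}c_{\lambda\mu}m_\mu\quad\text{such that}\quad \D P_\lambda=G(\lambda)P_\lambda.$$
If (\ref{generic}) holds for negative $r$ as well, then $P_\lambda=F(x,y(\lambda))z^\lambda$. Here $F$ is the product (\ref{def}), and it satisfies the duality
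$$F(x,y)/\Delta(x)=F(y,x)/\Delta(y).$$
\end{theorem}

\begin{pf}
By Theorem \ref{inv}, $\D m_\mu$ is $G(\mu)m_\mu$ plus lower orbit sums. For dominant $\mu<\lambda$, the ratio $G(\lambda)/G(\mu)=q^{(\lambda-\mu,\lambda+\mu)/2}\varrho(\lambda-\mu)$ is not $1$. So the $c_{\lambda\mu}$ are determined recursively. Under the stronger hypothesis, $\D$ has only one eigenvector in $z^\lambda\C[[x]]$ with leading term $z^\lambda$. By (\ref{rec}), it is $F(x,y(\lambda))z^\lambda$. The duality is Lemma \ref{char}(i).
\end{pf}

Note that $P_\lambda$ depends on $\varrho$ only through the $t_i$. When $t_\alpha=q_\alpha^{k_\alpha}$, we take $\varrho(\mu)=q^{(\rho_k,\mu)}$, where $\langle\rho_k,\alpha_i^\vee\rangle=k_{\alpha_i}$.

\begin{theorem}\label{special}
(i) If the root system is finite and spans $E$, then $\m=\m^*=1$, and $P_\lambda$ is Macdonald's polynomial with parameters $q_\alpha,t_\alpha$.

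(ii) If the root system is affine with null root $\delta$, then changing $\m,\m^*$ multiplies $P_\lambda$ by a power series in $x^\delta$ which depends on $\lambda$ only through $(\lambda,\delta)$.

(iii) If $t_\alpha=q_\alpha$ and $\m=\m^*$ is the inverse of the imaginary part of the Weyl--Kac denominator, then $P_\lambda$ is the irreducible character of highest weight $\lambda$.

(iv) Let $t_\alpha=q_\alpha^{k_\alpha}$ with $k_\alpha>0$ rational, and let $\m=\m^*\in\mathbb C[[x]]$. Then $P_\lambda$ has a limit $J_\lambda$ at $q=1$. The series $\m^{-1}\prod_{R^+}(1-x^\alpha)^{k_\alpha}J_\lambda$ is an eigenfunction of the Calogero--Sutherland operator
$$Hz^\mu=(\mu,\mu+2\rho_k)z^\mu-\sum_{\alpha\in R^+}k_\alpha(k_\alpha-1)(\alpha,\alpha)\frac{x^\alpha}{(1-x^\alpha)^2}z^\mu.$$
\end{theorem}

\begin{pf}
An element of least height in a $W$ orbit contained in $Q^+$ has $(\beta,\alpha_i)\le0$ for all $i$. Hence $\m$ and $\m^*$ are constant in finite type, and are series in $x^\delta$ in affine type.

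(i) Both sides are rational in the $t_i$, so we may assume that $t_\alpha=q_\alpha^{k_\alpha}$ with positive integers $k_\alpha$. Macdonald's weight
$$\nabla=\prod_{\alpha\in R^+}(x^\alpha;q_\alpha)_{k_\alpha}(x^{-\alpha};q_\alpha)_{k_\alpha}$$
is then a scalar multiple of $z^{2\rho_k}/\Delta\Delta^*$.

Pair $f,g\in\E$ by the constant term of $z^{2\rho_k}fg$. For this pairing, $G$ is self-adjoint and the adjoint of $[\beta,\gamma]$ is $[\beta,-\gamma]$. Since $G\Omega_{(-r)}=\Omega_{(1-r)}G$, the operator $\prod_{0<r<1}\Omega_{(r)}\cdot G$ is self-adjoint. So $\D$ is self-adjoint for the constant term of $\nabla fg$.

If $\mu<\lambda$ is dominant, then $G(-w_0\mu)=G(\mu)\ne G(\lambda)$, and hence $P_\lambda$ is orthogonal to $P_{-w_0\mu}$. It follows that $P_\lambda$ is orthogonal to $m_\mu(z^{-1})$ for all such $\mu$. This is Macdonald's definition.

(ii) On $z^\lambda\C[[x]]$ the operator $y^\delta$ is a scalar $\ell$, which is not a root of unity by (\ref{generic}). The $[a\delta,b\delta]$ are central in $\T$. So changing $\m,\m^*$ multiplies $\D$ on the left by a series $u(x^\delta)$, with $u(0)=1$, which depends on $\lambda$ only through $\ell$. Then $P_\lambda$ is multiplied by the solution of $c(x^\delta)=u(x^\delta)c(\ell x^\delta)$ with $c(0)=1$.

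(iii) Here $\Delta=\Delta^*$ is the inverse of the full denominator, and $\D=\Delta G\Delta^{-1}$. The function $G$ is constant on the weights $w(\lambda+\rho)-\rho$ of the Weyl--Kac numerator.

(iv) Put $q=e^\epsilon$. Then
\begin{align*}
\log\Omega&=-\sum_{\alpha\in R^+}\sum_{j\ge1}\frac{(1-t_\alpha^j)(1-q_\alpha^j/t_\alpha^j)}{j(1-q_\alpha^j)}x^{j\alpha}\\
&=\frac\epsilon2\sum_{\alpha,j}k_\alpha(1-k_\alpha)(\alpha,\alpha)x^{j\alpha}+O(\epsilon^2).
\end{align*}
Exactly $m$ rationals in $[0,1)$ have denominator dividing $m$. Therefore
\begin{equation}\label{conj}
(\Delta^*)^{-1}\D\Delta^*=\prod_{0\le r<1}\Omega_{(r)}\cdot G
\end{equation}
equals $1+\epsilon H/2+O(\epsilon^2)$. Moreover, $\Delta^*$ tends to $\m\prod(1-x^\alpha)^{-k_\alpha}$. Finally, $(\lambda,\lambda+2\rho_k)>(\mu,\mu+2\rho_k)$ for dominant $\mu<\lambda$. So the recursion for the eigenvector of $(\D-1)/\epsilon$ is regular at $\epsilon=0$.
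\end{pf}

In untwisted affine type, let all $k_\alpha$ equal $k$ and let $\m$ be the $k$th power of the series in (iii). Then (iv) is the equation which defines the affine Jacobi polynomials of [EK, Section 6].

The limit $q\to0$ requires an inequality which is not obvious when the form is indefinite.

\begin{lemma}\label{ineq}
Let $\lambda,\nu\in P^+$ and $\nu<\nu'\le\lambda$. If the stabilizer $W_\lambda$ is finite, then $(\nu',\nu')>(\nu,\nu)$.
\end{lemma}

\begin{pf}
Write $\lambda-\nu=\sum\gamma_i\alpha_i$ and $\beta=\nu'-\nu=\sum u_i\gamma_i\alpha_i$, with $0\le u_i\le1$. Then $2(\nu,\beta)+(\beta,\beta)$ equals
$$\sum_i\gamma_i\big((2u_i-u_i^2)(\alpha_i,\nu)+u_i^2(\alpha_i,\lambda)\big)-\frac12\sum_{i,j}(u_i-u_j)^2\gamma_i\gamma_j(\alpha_i,\alpha_j).$$
Every summand contributes a nonnegative amount. If the total is zero, then $\lambda$ is orthogonal to the support of $\beta$. That support is then of finite type, so $(\beta,\beta)>0$. This is a contradiction.
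\end{pf}

\begin{theorem}\label{padic}
Let $\varrho$ take positive real values with all $t_i<1$, let $\m,\m^*\in\mathbb C[[x]]$, and let $W_\lambda$ be finite. Then $P_\lambda$ is regular at $q=0$, and its value there is
\begin{equation}\label{HL}
\frac{\m^*}{W_\lambda(t)}\sum_{w\in W}z^{w\lambda}\prod_{\alpha\in R^+}\frac{1-t_\alpha x^{w\alpha}}{1-x^{w\alpha}}.
\end{equation}
Here $W_\lambda(t)$ is the Poincar\'e polynomial, and the factors are expanded in $\C[[x]]$.
\end{theorem}

\begin{pf}
The series $\psi=P_\lambda/\Delta^*=\sum\psi_\nu z^\nu$ is an eigenvector of (\ref{conj}), and $\Omega$ and $\Delta^*$ are regular at $q=0$. A monomial of slope $r$ which carries $z^\mu$ to a multiple of $z^{\mu'}$ contributes $q$ to the power $r((\mu',\mu')-(\mu,\mu))/2$.

The matrix entry of (\ref{conj}) from $\nu_0$ to $\nu$ is a sum over chains $\nu_0>\dots>\nu_l=\nu$ with slopes $1>r_1>\dots>r_l\ge0$. Put $r_0=1$ and $r_{l+1}=0$. The order at $q=0$ of the corresponding term is at least
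$$\sum_{j=0}^l(r_j-r_{j+1})(\nu_j,\nu_j)/2.$$
Suppose that $\nu$ is dominant and $\nu<\nu_0\le\lambda$. By Lemma \ref{ineq}, this number exceeds $(\nu,\nu)/2$, and $(\nu,\nu)/2$ is the order of $G(\lambda)-G(\nu)$.

Now use induction on $\hgt(\lambda-\nu)$. If $\nu<\lambda$ is dominant, the eigenvalue equation shows that $\psi_\nu$ vanishes at $q=0$. If $\nu$ is not dominant, the coefficient of $z^\nu$ in $P_\lambda$ equals that of a higher weight. Thus $P_\lambda$ is regular, and at $q=0$ the only dominant term of $P_\lambda/\Delta^*$ is $z^\lambda$. At most one element of $\E^W$ has this last property, because the maximal weights of an invariant series are dominant.

The series (\ref{HL}) is $w_i$ invariant, as one sees by combining the terms $w$ and $w_iw$ in each $i$-degree; see also [V]. After division by $\Delta^*|_{q=0}$, it becomes
$$W_\lambda(t)^{-1}\sum_wz^{w\lambda}\prod_{\alpha>0,\ w^{-1}\alpha<0}\frac{t_\alpha-x^\alpha}{1-t_\alpha x^\alpha}.$$
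Suppose that a weight $\nu=w\lambda-\sum n_\alpha\alpha$ in the term $w$ is dominant. Then $\lambda-\sum n_\alpha w^{-1}\alpha=w^{-1}\nu\le\nu\le\lambda$. So all $n_\alpha$ vanish and $w\in W_\lambda$. Hence the only dominant term is again $z^\lambda$.
\end{pf}

Let $t_\alpha^{-1}$ be the residue cardinality, and let $\m^*$ be the correction factor of [BKP] and [BGR]. Then (\ref{HL}) is, up to a scalar, their formula for the spherical function of a split $p$-adic Kac--Moody group.

\section{Spherical Vectors}

In this section we translate the invariance conditions for a quantum symmetric pair into equations in a braided algebra $N$, and we solve them in terms of one element $\Upsilon$.

Let $\g$ be a symmetrizable Kac--Moody algebra with simple roots $\pi_j$, $j\in J$. Let $(X,\tau)$ be an admissible pair in the sense of [Ko, Section 2]. In particular, $X\subset J$ is of finite type, with longest element $w_X$, and $\tau$ is a diagram involution. We use a rational weight space to which $\tau$ extends isometrically. Put $\Theta=-w_X\tau$ and $\tilde\mu=(\mu-\Theta\mu)/2$.

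From now on, $E$ is the $(-1)$ eigenspace of $\Theta$, and $I$ is the set of $\tau$ orbits in $J\setminus X$. For $j$ in the orbit $i$, set $a_i=\tilde\pi_j$ and $\alpha_i=2a_i$. These vectors are linearly independent, but they need not form a root basis.

Let $U$ be the quantized enveloping algebra with parameter $q^{-1}$. Thus $K_\mu$ acts on weight $\nu$ by $q^{-(\mu,\nu)}$, and $K_j=K_{\pi_j}$. The coproduct sends $u=E_j$ and $u=F_jK_j$ to $u\otimes1+K_j\otimes u$. For nonzero scalars $e_j$ we have
\begin{equation}\label{EF}
E_j(F_kK_k)-q^{(\pi_j,\pi_k)}(F_kK_k)E_j=\delta_{jk}e_j(1-K_j^2).
\end{equation}
Let $\M$ be generated by the $E_j,F_j$ with $j\in X$ and the $K_\mu$ with $\Theta\mu=\mu$. Let $\LL$ be generated by $\M$ and all the $K_\mu$. Kolb's coideal subalgebra $B$ is generated by $\M$ and
$$B_j=F_j+\varsigma_jT_{w_X}(E_{\tau j})K_j^{-1},\qquad j\notin X.$$
Here $T_{w_X}$ is Lusztig's automorphism, $\varsigma_j\in\C^\times$, and $\varsigma_j=\varsigma_{\tau j}$ if $(\pi_j,\Theta\pi_j)=0$.

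Let $L$ be a highest weight module. A functional on $L$, or a vector in the product of its weight spaces, is {\it spherical} if $B$ acts on it by the counit. Put $B_j=F_j$ for $j\in X$. We use the following fact from [Ko, Section 6]. There are monomials $B_{\mathbf j}$ in the $B_j$ which carry the highest weight vector of any Verma module to a basis, and $B=\sum B_{\mathbf j}\M'$, where $\M'$ is generated by the $E_j$ and $K_\mu$ in $\M$. Consequently:
\begin{equation}\label{iw}
\begin{minipage}{0.85\textwidth}
Every highest weight module is generated over $B$ by its highest weight vector. A Verma module with highest weight in $E$ has a nonzero spherical functional, unique up to a scalar.
\end{minipage}
\end{equation}

For $j\notin X$, the $\LL$ modules $V^j=(\ad\M)(F_jK_j)$ and $V^{+j}=(\ad\M)E_j$ are finite dimensional and simple [Ko, Lemma 3.5]. The first has highest vector $F_jK_j$. The second has lowest vector $E_j$ and highest vector $T_{w_X}(E_j)$. Set $V=\bigoplus V^j$, $V^+=\bigoplus V^{+j}$, and $V_i=\bigoplus_{j\in i}V^j$.

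Let $\ev:V^+\otimes V\to\C$ be the $\LL$ invariant pairing with $\ev(E_j\otimes F_kK_k)=\delta_{jk}e_j$. Comparing highest weights for $\M$, we obtain an $\M$ isomorphism $\theta:V\to V^+$ with $B_jK_j=F_jK_j-\theta(F_jK_j)$. Define $\iota=\iota^1\otimes\iota^2\in V\otimes V$, summation understood, by
$$\ev(\theta(v)\otimes\iota^1)\,\iota^2=v\qquad(v\in V).$$
It is $\M$ invariant, and it is a sum of components $\iota_i\in V_i\otimes V_i$.

Locally finite weight modules for $\LL$ have a braiding [J, Chapter 7]. On vectors of weights $\mu$ and $\nu$, it has the form
$$c(u\otimes u')=q^{(\mu,\nu)}\Big(u'\otimes u+\sum f u'\otimes e u\Big),$$
with $f$ of negative and $e$ of positive weight. Write $c=q^{(\tilde\mu,\tilde\nu)}b$. Then $b$ is a braiding which is natural for all $\M$ linear maps. We also use the mirror braiding $\tilde c=q^{(\tilde\mu,\tilde\nu)}b^{-1}$.

We call $B$ {\it standard} if $c(\iota_i)=\kappa_i\iota_i$ for scalars $\kappa_i$. Every admissible pair has standard parameters. Indeed, the condition is automatic if $\tau j=j$, as $V_i$ is then simple. If $\tau j\ne j$ and $(\pi_j,\Theta\pi_j)=0$, then $j,\tau j$ form a subdiagram $A_1\times A_1$ not joined to $X$, and the condition follows from $\varsigma_j=\varsigma_{\tau j}$. In the remaining case, $c$ exchanges the invariant lines of $V^j\otimes V^{\tau j}$ and $V^{\tau j}\otimes V^j$, and the condition fixes the free ratio $\varsigma_j/\varsigma_{\tau j}$ up to sign.

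We assume that $B$ is standard, and we choose $\varrho$ so that
$$t_i=q_i/\kappa_i.$$

Let $N\subset U$ be the subalgebra generated by $V$, graded by $\deg V_i=a_i$. The algebra generated by all the $F_jK_j$ is the tensor product of $N$ and the subalgebra generated by those with $j\in X$ (see [R]). So for $\lambda\in E$, the module $M(\lambda)$ parabolically induced from the character $\lambda$ of $\LL$ is free over $N$ on its highest vector $v_\lambda$. We identify it with $N$. Its simple quotient is denoted by $L(\lambda)$.

For a quotient $L$ of $M(\lambda)$, define an $\LL$ linear map $d:L\to V\otimes L$ by $wl=(\ev\otimes1)(w\otimes dl)$ for $w\in V^+$. On the tensor algebra $T(V)$, define $\partial$ and $\partial'$ by $\partial v=v\otimes1$, $\partial'v=1\otimes v$, and
$$\partial(uu')=(\partial u)u'+u\star\partial u',\qquad\partial'(uu')=u\,\partial'u'+(\partial'u)\star u'.$$
In each case, $\star$ means that the separate tensor factor $V$ is first exchanged with the other term by $c$, and then the adjacent terms are multiplied.

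\begin{lemma}\label{dlemma}
Let $l\in L$ be $\M$ invariant of weight $\mu$, and let $s$ act on $V_i$ by $s_i=q^{-(\alpha_i,\mu)}$. For $u\in T(V)$,
\begin{equation}\label{dform}
d(ul)=(\partial u-s\,c\,\partial'u)\,l+u\star dl.
\end{equation}
The maps $\partial$ and $\partial'$ descend to $N$, and $\partial$ is injective in nonzero degrees.
\end{lemma}

\begin{pf}
We claim that $d(vl')=v\otimes l'-c^2(v\otimes l')+v\star dl'$ for $v\in V$ and every $l'\in L$. After contraction with $V^+$, both sides are $\LL$ linear maps $V^+\otimes V\otimes L\to L$. The module $V^{+j}\otimes V^k$ is generated by $E_j\otimes F_kK_k$, the product of a lowest and a highest vector. On $E_j\otimes F_kK_k\otimes l'$, the formula for $c$ reduces the claim to (\ref{EF}).

Formula (\ref{dform}) follows by induction on the length of $u$. Take $L=M(\lambda)$ and $l=v_\lambda$. As $\lambda$ varies, $s$ runs over a Zariski dense set. So $\partial$ and $\partial'$ descend separately.

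For $u\in N$, write $(\ad E_j)u=u'_j+u''_jK_j^2$, where $u'_j$ and $u''_j$ are the skew derivatives of $u$. If $\partial u=0$, then $u'_j=0$ for $j\notin X$. If $u$ is moreover a highest weight vector for $\LL$, then $u'_j=0$ for $j\in X$ as well. Hence $u$ is a scalar by [Lu, Lemma 1.2.15]. Since $\ker\partial$ is a locally finite $\LL$ module, the last assertion follows.
\end{pf}

The elements $B_j$ and $B_jK_j$ generate the same right ideal. So a functional $\eta$ is spherical exactly when it is $\M$ invariant and
\begin{equation}\label{eta}
\eta(vl)=\eta(\theta(v)l)\qquad(v\in V,\ l\in L).
\end{equation}
Using $K_jB_j$ in the same way, a vector $\xi^B$ is spherical exactly when it is $\M$ invariant and $\theta(v)\xi^B=q_iv\xi^B$ for $v\in V_i$. In $L(\lambda)$, these equations determine $\xi^B$ from its top component, and they force its weights to lie in $\lambda-Q^+$. Let $\xi$ be obtained by dividing the component $\xi^B_{\lambda-\beta}$ by $\prod q_i^{\beta_i}$. The equations become
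\begin{equation}\label{xi}
d\xi=\iota^1\otimes\iota^2\xi.
\end{equation}

Suppose that $L(\lambda)$ has both a spherical vector and a spherical functional, normalized by $\xi^B_\lambda=v_\lambda$ and $\eta(v_\lambda)=1$. Its {\it zonal spherical function} is the shifted restriction of their matrix coefficient to the torus:
\begin{equation}\label{zsf}
\varphi_\lambda=\sum_{\beta\in Q^+}\varrho(\beta)^{-1}\eta(\xi^B_{\lambda-\beta})z^{\lambda-\beta}=\sum_{\beta\in Q^+}\kappa^\beta\eta(\xi_{\lambda-\beta})z^{\lambda-\beta}.
\end{equation}

We next put a form on $N$. Let $\wp$ be the anti-involution of $U$ which fixes the $K_\mu$ and exchanges $E_j$ with $F_jK_j$. It preserves the coproduct, so $\wp S=S^{-1}\wp$, where $S$ is the antipode. Give each $V^j$ a nondegenerate symmetric form which is contravariant for $\wp|_\LL$. With the product forms, the transpose of $c:A\otimes A'\to A'\otimes A$ is $c:A'\otimes A\to A\otimes A'$. Indeed, both maps are $\LL$ linear, and they agree when the first factor is a highest weight vector.

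Put $\bar v=\iota^1(\iota^2,v)$ and $\hat v=(v,\iota^1)\iota^2$. These two operators on $V$ are transposes of each other. The invariance of $\iota$ gives $\overline{mv}=S\wp(m)\bar v$ for $m\in\M$. As $(S\wp)^2=1$, the square of $v\mapsto\bar v$ is a scalar on each $V^j$. The scalars for $j$ and $\tau j$ agree, since the map exchanges $V^j$ and $V^{\tau j}$. We rescale the form on each $V_i$ so that both operators are involutions.

Write $d_v=((v,\cdot)\otimes1)d$. Then $\theta(v)$ acts as $d_{\hat v}$. Let $L_u$ and $R_u$ denote left and right multiplication in $N$, and let $\mult$ denote the multiplication map.

\begin{lemma}\label{form}
(i) There is a nondegenerate symmetric graded contravariant form on $N$ with $(1,1)=1$, $(vu,u')=(v\otimes u,\partial u')$, and $(uv,u')=(u\otimes v,\partial'u')$.

(ii) There is an anti-automorphism $\sigma$ of $N$ with $\sigma(v)=\bar v$. It satisfies $\partial\sigma=(\sigma\otimes\sigma)\circ\mathrm{flip}\circ\partial'$.

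(iii) There is an invertible, symmetric, $\LL$ linear map $\Gamma:N\to N$, equal to the identity on $\C\oplus V$, with $\Gamma(uu')=\mult\tilde c(\Gamma u\otimes\Gamma u')$.
\end{lemma}

\begin{pf}
On $V^{\otimes k}$, the $k$-fold iterates of $\partial$ and of $\partial'$ both equal the quantum symmetrizer $\mathfrak S$. This is the sum of the positive permutation braids in the operators $c_1,\dots,c_{k-1}$. By Lemma \ref{dlemma}, $N=T(V)/\ker\mathfrak S$. As $c$ is symmetric, so is $\mathfrak S$, and $(u,\mathfrak Su')$ is the form in (i).

By naturality of $b$, the nested tensor $(1\otimes\iota\otimes1)\iota$ has the same image under $c\otimes1\otimes1$ and under $1\otimes1\otimes c$. Since $c$ is symmetric, this says that $c$ commutes with $v\otimes v'\mapsto\bar v'\otimes\bar v$. Therefore the map $v_1\otimes\dots\otimes v_k\mapsto\bar v_k\otimes\dots\otimes\bar v_1$ conjugates $c_j$ to $c_{k-j}$. This gives (ii).

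Let $\Gamma$ be the half twist for $\tilde c$. In each degree it is a scalar multiple of the inverse half twist for $c$. The latter is symmetric and commutes with $\mathfrak S$. The product formula in (iii) holds in the braid group.
\end{pf}

Let $\Lambda_i$ act on $N$ in degree $\beta$ by $q^{(a_i,\beta)}$. If $u$ is $\M$ invariant and $v\in V_i$, then
\begin{equation}\label{pass}
c(u\otimes v)=v\otimes\Lambda_iu,\qquad c(v\otimes u)=\Lambda_iu\otimes v.
\end{equation}
In identities involving $\Lambda_i$, it is understood that the separate tensor factor $V$ is projected to $V_i$. For a sum $u=\sum_{\beta\in Q^+}u_\beta$ and a family $h=(h_i)$, put $u(h)=\sum h^\beta u_\beta$.

\begin{lemma}\label{ups}
There is a unique sum $\Upsilon=\sum_{\beta\in Q^+}\Upsilon_\beta$ of $\M$ invariant elements of $N$ with $\Upsilon_0=1$ and
$$\partial\Upsilon=\iota^1\otimes\iota^2\Upsilon.$$
It satisfies $\partial'\Upsilon=\Upsilon\iota^1\otimes\iota^2$ and $\sigma\Upsilon=\Upsilon$. The spherical functional on $M(\lambda)$ is $(\Upsilon\,\Upsilon(s)^{-1},\cdot\,)$, where $s_i=q^{-(\alpha_i,\lambda)}$.
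\end{lemma}

\begin{pf}
The functional of (\ref{iw}) vanishes on $UF_jv_\lambda=BF_jv_\lambda$ for $j\in X$. So it descends to $M(\lambda)$. By (\ref{eta}) and (\ref{dform}), its values are polynomials in $s$, and by density we may set $s=0$. Write the resulting functional as $(\Upsilon,\cdot\,)$. Then (\ref{eta}) becomes $L_v^T\Upsilon=\hat v\Upsilon$, which is the required equation. The injectivity of $\partial$ gives uniqueness, and shows that the degrees lie in $Q^+$.

Put $C=\partial'\Upsilon-\Upsilon\iota^1\otimes\iota^2$. Using $(\partial\otimes1)\partial'=(1\otimes\partial')\partial$ and (\ref{pass}), we find
\begin{align*}
(\partial\otimes1)\partial'\Upsilon&=\iota^1\otimes\iota^2\partial'\Upsilon+\textstyle\sum_i\iota_i^1\otimes\Lambda_i\Upsilon\otimes\iota_i^2,\\
(\partial\otimes1)(\Upsilon\iota^1\otimes\iota^2)&=(\partial\Upsilon)\iota^1\otimes\iota^2+\textstyle\sum_i\iota_i^1\otimes\Lambda_i\Upsilon\otimes\iota_i^2.
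\end{align*}
Thus $(\partial\otimes1)C=\iota^1\otimes\iota^2C$. As $C$ has no component in $\C\otimes V$, induction gives $C=0$. Now $\bar\iota^2\otimes\bar\iota^1=\iota$. So by Lemma \ref{form}(ii), $\sigma\Upsilon$ satisfies the equation which defines $\Upsilon$.

By (\ref{dform}) and (\ref{pass}), an invariant functional $(H,\cdot\,)$ satisfies (\ref{eta}) exactly when
$$L_v^TH=\hat vH-s_i(\Lambda_iH)\hat v\qquad(v\in V_i).$$
For invariant $u$ we have $L_v^T(uu')=(L_v^Tu)u'+(\Lambda_iu)L_v^Tu'$. Put $A=\Upsilon(s)^{-1}$. Applying this rule to $A\Upsilon(s)=1$ gives $L_v^TA=-s_i(\Lambda_iA)\hat v$. Applying it to $H=\Upsilon A$ gives the displayed equation.
\end{pf}

Let $y^\gamma$ and $G$ act on a vector of weight $\mu$ as they do on $z^{\tilde\mu}$. We also need the {\it formal module}. This is $N$ with scalars extended to $\C[[y]]$ and with $d=\partial-s\,c\,\partial'$, where $s_i=t_iy_i$. Here $y^\gamma$ acts in degree $\beta$ by $q^{(\beta,\gamma)}y^\gamma$. We normalize $G(\lambda)=1$, so that $G$ acts in degree $\beta\in Q^+$ by $q^{(\beta,\beta)/2}y^\beta$. Formula (\ref{dform}) and the description of $\eta$ in Lemma \ref{ups} are polynomial in $s$. So they remain valid in the formal module.

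\begin{proposition}\label{abrr}
The formal module has a unique $\M$ invariant solution $\xi$ of (\ref{xi}) with top component $1$. This vector, and every $\M$ invariant solution in a module $L(\lambda)$, satisfies
$$\Upsilon G\xi=G(\lambda)\xi.$$
\end{proposition}

\begin{pf}
Put $e(u)=du-\iota^1\otimes\iota^2u$, and let $u\in N$ be invariant. Since $G(\mu-\alpha_i)/G(\mu)=\kappa_iq^{-(\alpha_i,\mu)}$, we have
\begin{equation}\label{Ge}
Ge(u)=dGu-\kappa_is_i\,\iota^1\otimes\iota^2\Lambda_i^2Gu.
\end{equation}
Lemma \ref{ups}, (\ref{pass}), and $c(\iota_i)=\kappa_i\iota_i$ give
\begin{align*}
\partial(\Upsilon u)&=\iota^1\otimes\iota^2\Upsilon u+(1\otimes L_{\Lambda_i\Upsilon})\partial u,\\
c\,\partial'(\Upsilon u)&=(1\otimes L_{\Lambda_i\Upsilon})\big(c\,\partial'u+\kappa_i\,\iota^1\otimes\iota^2\Lambda_i^2u\big).
\end{align*}
Replace $u$ by $Gu$ and compare with (\ref{Ge}). This yields
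\begin{equation}\label{inter}
e(\Upsilon Gu)=(1\otimes L_{\Lambda_i\Upsilon})\,Ge(u).
\end{equation}
Invariants of $L(\lambda)$ lift to $M(\lambda)$ by complete reducibility, so (\ref{inter}) holds in $L(\lambda)$. There $\Upsilon G\xi$ is a solution of (\ref{xi}) with the same top component as $G(\lambda)\xi$. Hence the two are equal.

In the formal module, $1-G$ is invertible in nonzero degrees. So $\xi=\Upsilon G\xi$ has a unique solution with top component $1$. By (\ref{inter}), a component of $e(\xi)$ of least degree is fixed by $G$, and is therefore zero. Thus $e(\xi)=0$. Uniqueness holds because $d$ reduces to $\partial$ at $y=0$.
\end{pf}

\section{Radial Components and Duality}

Let $\xi$ and $\eta$ belong to the formal module, and define the {\it formal spherical function} by
$$F(x,y)=\sum_{\beta\in Q^+}\kappa^\beta x^\beta\,\eta(\xi_\beta).$$
Then $F(0,y)=1$, and $\Delta=F(x,0)$ is given by
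\begin{equation}\label{Delta}
\Delta(x)=\sum_\beta\kappa^\beta(\Upsilon_\beta,\Upsilon_\beta)x^\beta.
\end{equation}
In this section we verify the two remaining hypotheses of Lemma \ref{char}(ii). The first comes from the radial component of $\Upsilon G$.

\begin{lemma}\label{radial}
There is a subdiagonal $n\in\T$ such that $F=n\sh(F)$ and $nG\varphi_\lambda=G(\lambda)\varphi_\lambda$ for every zonal spherical function $\varphi_\lambda$.
\end{lemma}

\begin{pf}
Work in $L(\lambda)$ or in the formal module, and put $\zeta=G\xi$. For a sum $l$ of vectors $l_{\lambda-\beta}$ of restricted weights $\lambda-\beta$, set
$$\langle l\rangle=\sum_{\beta\in Q^+}\kappa^\beta\eta(l_{\lambda-\beta})z^{\lambda-\beta}.$$
This operation commutes with $y^\gamma$ and $G$, and $\langle\xi\rangle=\varphi_\lambda$.

Let $u=vu'$ be a homogeneous element of $N$ of degree $\beta\in Q^+$, with $v\in V_i$. By (\ref{eta}), $\langle u\zeta\rangle=\kappa_ix_i\langle d_{\hat v}(u'\zeta)\rangle$. Expand the right side by (\ref{dform}). There the factor $s_i$ is the operator $t_iy_i$ applied to $\zeta$. By (\ref{xi}), the $V_i$ component of $d\zeta$ is $q_i\iota_i^1\otimes\iota_i^2y_i\zeta$. Moving $y_i$ to the left only changes scalars. Hence
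$$\langle u\zeta\rangle=x_i\langle u_1\zeta\rangle+x_iy_i\langle(u_2+u_3)\zeta\rangle,$$
where $u_1,u_2$ have degree $\beta-\alpha_i$ and $u_3$ has degree $\beta$. These three elements do not depend on the module.

Repeat this step on all terms of nonzero degree. After $k$ steps, the remainder has order at least $k$ in $x$. In the limit, $\langle u\zeta\rangle=n_u\langle\zeta\rangle$, where $n_u$ is a series in the $x_i$ and $x_iy_i$ of order at least $\hgt\beta$. So $n=\sum_\beta n_{\Upsilon_\beta}$ is well defined and subdiagonal. Proposition \ref{abrr} gives
$$G(\lambda)\langle\xi\rangle=\langle\Upsilon\zeta\rangle=nG\langle\xi\rangle.$$
In the formal module, this is the identity $F=n\sh(F)$.
\end{pf}

For the second hypothesis, we write $F/\Delta$ as a matrix coefficient of a symmetric operator between two copies of the same vector.

\begin{theorem}\label{dual}
The series $F(x,y)/\Delta(x)$ is symmetric in $x$ and $y$.
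\end{theorem}

\begin{pf}
In this proof $x$ and $y$ are commuting variables. Write $\zeta[y]=G\xi\in N[[y]]$. By (\ref{Ge}), it satisfies
\begin{equation}\label{zeta}
(\partial-s_ic\,\partial')\zeta=\kappa_is_i\,\iota^1\otimes\iota^2\Lambda_i^2\zeta
\end{equation}
with $s_i=t_iy_i$. A solution of this equation is determined by its top component.

Put $A=\Upsilon((q_ix_iy_i)_i)^{-1}$. This series is symmetric in $x$ and $y$, and it is fixed by $\sigma$. By Lemma \ref{ups} and Proposition \ref{abrr},
\begin{equation}\label{five}
F=\big(\Upsilon(\kappa x)A,\ \Upsilon\zeta[y]\big)=\big(\Upsilon(\kappa x),\ R_A^T(\Upsilon\zeta[y])\big).
\end{equation}

Naturality of $b$ gives $(1\otimes c)(\iota\otimes u)=(\tilde c\otimes1)(u\otimes\iota)$. Combine this with $\partial'\Upsilon=\Upsilon\iota^1\otimes\iota^2$ and Lemma \ref{form}(iii). We obtain, for every $u\in N$,
$$R_v^T(\Upsilon u)=\Upsilon\,T_vu,\qquad\text{where}\quad T_v=R_v^T+\Gamma R_{\bar v}\Gamma^{-1}.$$
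Thus $R_A^T(\Upsilon u)=\Upsilon T_Au$, where $T_{v_1\cdots v_k}=T_{v_1}\cdots T_{v_k}$. Since $\Gamma$ is symmetric and $v\mapsto\bar v$ is an involution,
\begin{equation}\label{Tsym}
\Gamma T_v^T\Gamma^{-1}=T_{\bar v}.
\end{equation}
Hence $\Gamma T_A^T\Gamma^{-1}=T_{\sigma A}=T_A$. In other words, $\Gamma^{-1}T_A$ is symmetric.

Define an $\M$ invariant sum $\omega$ by $(\omega,u)=(\Upsilon(\kappa x),\Upsilon u)$. Its top component is $\Delta(x)$. For $v\in V_i$ we have $R_v^T\Upsilon(\kappa x)=\kappa_ix_i\Upsilon(\kappa x)\bar v$. Therefore
$$(\omega,uv)=\kappa_ix_i\big(\Upsilon(\kappa x)\bar v,\Upsilon u\big)=\kappa_ix_i(\omega,T_{\bar v}u).$$
Put $\zeta'=\Gamma\omega$. By (\ref{Tsym}), this says that $\Gamma R_v^T\Gamma^{-1}\zeta'=\kappa_ix_iT_v\zeta'$. Transposing the product formula for $\Gamma$ gives $(\Gamma\otimes1)\partial'\Gamma^{-1}=\tilde c^{-1}\partial$. As $\zeta'$ is invariant, we conclude that
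\begin{equation}\label{zetap}
\tilde c^{-1}\partial\zeta'=\kappa_ix_i\big(\partial'\zeta'+\iota^1\Lambda_i\zeta'\otimes\iota^2\big).
\end{equation}

Now apply $c$. Every invariant in $V_i\otimes N$ has the form $(1\otimes g)\iota_i$ with $g$ an $\M$ linear map. So $c\,\tilde c^{-1}=b^2$ acts on it by the same scalar as on $\iota_i$, namely $\kappa_i^2/q_i=\kappa_i/t_i$. Using (\ref{pass}) on the right side, (\ref{zetap}) becomes
$$\partial\zeta'=t_ix_i\big(c\,\partial'\zeta'+\kappa_i\,\iota^1\otimes\iota^2\Lambda_i^2\zeta'\big).$$
This is (\ref{zeta}) with $x$ in place of $y$. Hence $\zeta'=\Delta(x)\zeta[x]$, and (\ref{five}) gives
$$F(x,y)/\Delta(x)=\big(\zeta[x],\ \Gamma^{-1}T_A\,\zeta[y]\big).$$
The right side is symmetric in $x$ and $y$.
\end{pf}

Lemma \ref{char}(ii), Lemma \ref{radial} and Theorem \ref{dual} together prove the following.

\begin{theorem}\label{general}
Let $(U,B)$ be any standard quantum symmetric Kac--Moody pair. There is a weight pair $(\Delta,\Delta^*)$, with $\Delta$ given by (\ref{Delta}), such that the formal spherical function is the product $F$ of (\ref{def}). The corresponding operator $\D$ satisfies
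$$\D\varphi_\lambda=G(\lambda)\varphi_\lambda$$
for every zonal spherical function $\varphi_\lambda$.
\end{theorem}

\section{Identifying the Zonal Spherical Functions}

It remains to show that the weight pair of Theorem \ref{general} is a Macdonald pair. For $i\in I$, let $U_i$ be generated by $\LL$ and the $E_j,F_j$ with $j\in i$. In this section we assume:

\medskip
\centerline{Each subdiagram $X\cup i$ is of finite type, with restricted roots $\{\pm a_i\}$.}
\medskip

\noindent The five possibilities are listed in the appendix. For $j\in i$, either $\Theta\pi_j=-\pi_j$ or $(\pi_j,\Theta\pi_j)=0$. For a node $j'$ in another orbit $i'$, the number $\langle\alpha_{i'},\alpha_i^\vee\rangle$ is accordingly $\langle\pi_{j'},\pi_j^\vee\rangle$ or $\langle\pi_{j'},\pi_j^\vee+(-\Theta\pi_j)^\vee\rangle$. Both are nonpositive integers, so the $\alpha_i$ form a root basis. Similarly, each $\lambda\in P^+$ is dominant integral for $\g$.

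The reflection $w_i$ is the restriction to $E$ of the reflection in $\pi_j$, or of the product of the reflections in $\pi_j$ and $\Theta\pi_j$. These elements commute with $\Theta$. So the multiplicity $m(\alpha)$ of the restricted root $\alpha/2$ in $\g$ is $W$ invariant.

We use the rank one case of [L1, Theorem 3.4] and [L2, Theorem 8.2]. It consists of the following two statements.
\begin{enumerate}
\item[(a)] A finite dimensional simple $U_i$ module of highest weight $\mu$ has a spherical vector, or a spherical functional, exactly when $\mu\in E$ and $l=\langle\mu,\alpha_i^\vee\rangle\in\mathbb N$.
\item[(b)] Put $t'=q_i^{m(\alpha_i)/2}$. There is a scalar $h\ne0$, independent of $\mu$, such that the zonal spherical function is the rescaled $q$-ultraspherical polynomial
\begin{equation}\label{ultra}
\sum_{k=0}^l\frac{(t';q_i)_k(s_i;q_i)_k}{(q_i;q_i)_k(q_is_i/t';q_i)_k}\Big(\frac{q_ih}{t'}\Big)^kx_i^kz^\mu,\qquad s_i=q_i^{-l}.
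\end{equation}
\end{enumerate}
Letzter works with left coideals. The one-sided ideals which define her spherical vectors and functionals agree with ours after rescaling the generators of $U$, and this only affects $h$; see also [Sc]. The polynomial is unchanged when $q_i$ and $t'$ are both inverted.

\begin{lemma}\label{norm}
We have $t_i=q_i^{m(\alpha_i)/2}$ and $h=1$. Setting $x_j=0$ for $j\ne i$ in $(\Delta,\Delta^*)$ gives $(\Delta_{\alpha_i},\Delta^*_{\alpha_i})$.
\end{lemma}

\begin{pf}
Setting $x_j=0$ for $j\neq i$ in $F$ gives the formal spherical function of $U_i$. In a fixed degree, the induced and simple modules agree for large $l$. So the coefficients of this function are those of (\ref{ultra}), as rational functions of $s_i$.

By Lemma \ref{ups} and Proposition \ref{abrr}, the coefficient of $x_i$ is
$$\kappa_i(\Upsilon_{\alpha_i},\Upsilon_{\alpha_i})\frac{1-s_i}{1-\kappa_is_i}.$$
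Comparison with (\ref{ultra}) gives $\kappa_i=q_i/t'$, that is, $t_i=t'$. So the formal spherical function of $U_i$ is $F_i(hx_i,y_i)$.

Suppose that $t_i\ne q_i$. Then $x_iy_i^2$ and $x_i^2y_i$ have the same nonzero coefficient in $\Delta_{\alpha_i}^{-1}F_i$. Theorem \ref{dual} gives $h=h^2$, so $h=1$.

If $t_i=q_i$, the type is $A_1\times A_1$. In an orthonormal weight basis of $V_i$, we then have $\iota_i=\pm(v_1\otimes v_2+v_2\otimes v_1)$ and $\Upsilon_{\alpha_i}=\pm v_1v_2$. So the coefficient of $x_i$ is $1$, and again $h=1$. The last assertion follows from Lemma \ref{rankone}(i), since $F$ determines the weight pair.
\end{pf}

Let $\rho$ be a Weyl vector of $\g$. Since $m(\alpha_i)=2(\rho,a_i)/(a_i,a_i)$, we may now take $\varrho(\mu)=q^{(\rho,\mu)}$. So (\ref{zsf}) involves the customary shift by $\rho$, and $G(\lambda)=q^{(\lambda,\lambda+2\rho)/2}$.

\begin{lemma}\label{ch}
For every $\lambda\in P^+$, the function $\varphi_\lambda$ exists and is $W$ invariant.
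\end{lemma}

\begin{pf}
The kernel of the map from the Verma module onto $L(\lambda)$ is generated by the highest weight vectors $u_j=F_j^{\langle\lambda,\pi_j^\vee\rangle+1}v_\lambda$ [Lu, Corollary 6.2.3]. By (\ref{iw}), $Uu_j=Bu_j$. Each $u_j$ lies in some $U_iv_\lambda$. The spherical functional on that module is unique, and by (a) it factors through the finite dimensional quotient. So $\eta(u_j)=0$, and $\eta$ descends to $L(\lambda)$.

The maps $v\mapsto\wp(v)$ and $v\mapsto\theta(\hat v)$ from $V^j$ to $V^{+j}$ both carry the action of $m\in\M$ to that of $S^{-1}\wp(m)$. After rescaling $\wp$ on the generators with $j\notin X$, they therefore agree. The symmetric contravariant form $\{\ ,\ \}$ on $L(\lambda)$ then satisfies $\{vl,l'\}=\{l,d_vl'\}$. Define $\xi$ by $\{\xi,\cdot\,\}=\eta$. It is $\M$ invariant, and
$$\{d_v\xi,l\}=\eta(vl)=\eta(d_{\hat v}l)=\{\hat v\xi,l\}.$$
This is (\ref{xi}), so $\varphi_\lambda$ exists.

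Finally, $L(\lambda)$ is a direct sum of finite dimensional simple $U_i$ modules. The components of $\xi^B$ and the restrictions of $\eta$ are spherical for $U_i$. So $\varphi_\lambda$ is a sum of multiples of polynomials (\ref{ultra}) with $h=1$. Each of these is $w_i$ invariant.
\end{pf}

\begin{theorem}\label{main}
Let $(U,B)$ be a standard quantum symmetric Kac--Moody pair whose rank one subpairs are of finite type with reduced restricted roots. Then $(\Delta,\Delta^*)$ is a Macdonald pair, with
$$q_\alpha=q^{(\alpha,\alpha)/2},\qquad t_\alpha=q_\alpha^{m(\alpha)/2}.$$
For every $\lambda\in P^+$, the zonal spherical function $\varphi_\lambda$ is the Macdonald polynomial $P_\lambda$ of this pair.
\end{theorem}

\begin{pf}
By Lemma \ref{ch}, the $\varphi_\lambda$ form a topological basis of $\E^W$. So $\D$ preserves $\E^W$ by Theorem \ref{general}.

Fix $i$ and an integer $d\ge0$. Choose $\lambda\in P^+$ with $(\lambda,\alpha_i)=0$ and $\langle\lambda,\alpha_j^\vee\rangle>d$ for $j\ne i$. All terms of $m_\lambda$ other than $z^\lambda$ have $i$-degree greater than $d$. So $n(x,y(\lambda))$ is $w_i$ invariant up to $i$-degree $d$. For these $\lambda$, we have $y_i(\lambda)=t_i^{-1}$, while the other $y_j(\lambda)$ run over a Zariski dense set. We conclude:
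\begin{equation}\label{ninv}
\begin{minipage}{0.85\textwidth}
At $y_i=t_i^{-1}$, the coefficient in $n$ of each monomial in the $y_j$, $j\ne i$, is a $w_i$ invariant series in $x$.
\end{minipage}
\end{equation}

Put $k=\Delta/\Delta_{\alpha_i}$ and $k^*=\Delta^*/\Delta^*_{\alpha_i}$. First keep only the terms $[\beta,\gamma]$ of $n$ with $\gamma_j=0$ for all $j\ne i$. This operation is multiplicative. By (\ref{def}) and Lemma \ref{norm}, it yields $kn_i$. Since $n_i(x_i,t_i^{-1})=1$, (\ref{ninv}) shows that $k$ is $w_i$ invariant.

Next keep only the terms with $\gamma_j=\beta_j$ for all $j\ne i$. This operation is multiplicative on subdiagonal elements, and it yields
$$n_i\sh(k^*)^{-1}=\D_i(k^*)^{-1}G^{-1}.$$
The reflection $w_i$ does not change the $\beta_j$ with $j\ne i$. So (\ref{ninv}) shows that this operator carries $z^0$ to a $w_i$ invariant series. By Lemma \ref{rankone}(ii) and the injectivity of $\D_i$, the series $(k^*)^{-1}$ is $w_i$ invariant.

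Since $w_i$ permutes $R^+\setminus\{\alpha_i\}$, the series $\m$ and $\m^*$ defined by (\ref{pair}) are $w_i$ invariant for every $i$. Thus $(\Delta,\Delta^*)$ is a Macdonald pair. Condition (\ref{generic}) holds because $m(\alpha)>0$. The uniqueness in Theorem \ref{exist} gives $\varphi_\lambda=P_\lambda$.
\end{pf}

If $\g$ is affine, the form on the span of the $\alpha_i$ is positive semidefinite. Its radical is spanned by the null root of $\g$, which is a positive combination of all the $\alpha_i$. So the restricted root system is affine, and Theorem \ref{special}(ii) applies.

\begin{corollary}
In Theorem \ref{main}, suppose that $\g$ is affine. Let $P^\circ_\lambda$ be the Macdonald polynomial with $\m=\m^*=1$, whose operator (\ref{def}) involves only the products over real roots. Then $\varphi_\lambda=c(x^\delta)P_\lambda^\circ$, where the power series $c$ depends on $\lambda$ only through its level.
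\end{corollary}

\section{Appendix}

The table lists the rank one subpairs allowed in Section 6, following [L2, (4.2)--(4.6)]. Components of $X$ not joined to $i$ are omitted. The values of $q_i$ and $t_i$ are given for $(\pi_j,\pi_j)=2$, where $j\in i$. In general, replace $q$ by $q^{(\pi_j,\pi_j)/2}$.
$$\begin{array}{l|l|c|c|c}
\text{diagram}&\text{orbit }i&m(\alpha_i)&q_i&t_i\\\hline
A_1&\{1\}&1&q^4&q^2\\
A_1\times A_1&\text{both nodes}&2&q^2&q^2\\
A_3&\{2\}&4&q^2&q^4\\
B_r,\ r\ge2&\{1\}&2r-1&q^2&q^{2r-1}\\
D_r,\ r\ge4&\{1\}&2r-2&q^2&q^{2r-2}
\end{array}$$

\noindent The following are examples to which Theorem \ref{main} applies. In each of them, $\tau$ is the identity.

\medskip\noindent{\bf Split pairs.} Here $\g$ is arbitrary and $X$ is empty. In affine type, $B$ is a generalized $q$-Onsager algebra. The $\alpha_i$ have the Cartan matrix of $\g$, and $t_\alpha=q_\alpha^{1/2}$.

\medskip\noindent{\bf Affine AII.} Here $\g$ is of type $A_{2r-1}^{(1)}$ with $r\ge2$, and $X$ consists of the odd nodes. The restricted root system is of type $A_{r-1}^{(1)}$, and $t_\alpha=q_\alpha^2$.

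\medskip\noindent{\bf Affine EIV.} Here $\g$ is of type $E_6^{(1)}$, and $X$ is the subdiagram $D_4$. The restricted root system is of type $A_2^{(1)}$, and $t_\alpha=q_\alpha^4$.

\bigskip
\centerline{REFERENCES}
\medskip
\parindent=0pt
\parskip=5pt

[ABRR] D. Arnaudon, E. Buffenoir, E. Ragoucy, and Ph. Roche, Universal solutions of quantum dynamical Yang--Baxter equations, {\it Lett. Math. Phys.} {\bf 44} (1998), 201--214.

[BGR] N. Bardy-Panse, S. Gaussent, and G. Rousseau, Macdonald's formula for Kac--Moody groups over local fields, {\it Proc. London Math. Soc.} {\bf 119} (2019), 135--175.

[BK] M. Balagovi\'c and S. Kolb, Universal K-matrix for quantum symmetric pairs, {\it J. Reine Angew. Math.} {\bf 747} (2019), 299--353.

[BKP] A. Braverman, D. Kazhdan, and M. Patnaik, Iwahori--Hecke algebras for $p$-adic loop groups, {\it Invent. Math.} {\bf 204} (2016), 347--442.

[BW] H. Bao and W. Wang, A new approach to Kazhdan--Lusztig theory of type B via quantum symmetric pairs, {\it Ast\'erisque} {\bf 402} (2018).

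[C] I. Cherednik, {\it Double Affine Hecke Algebras}, Cambridge University Press (2005).

[EK] P. Etingof and A. Kirillov, Jr., On the affine analogue of Jack and Macdonald polynomials, {\it Duke Math. J.} {\bf 78} (1995), 229--256.

[EV] P. Etingof and A. Varchenko, Traces of intertwiners for quantum groups and difference equations, I, {\it Duke Math. J.} {\bf 104} (2000), 391--432.

[GM] A. Garsia and A. Mellit, Five-term relation and Macdonald polynomials, {\it J. Combin. Theory Ser. A} {\bf 163} (2019), 182--194.

[GR] G. Gasper and M. Rahman, {\it Basic Hypergeometric Series}, second edition, Cambridge University Press (2004).

[H] S. Han, Spherical functions of the quantum symmetric pair of type FII, arXiv:2611.19024.

[J] J.C. Jantzen, {\it Lectures on Quantum Groups}, American Mathematical Society (1996).

[Ko] S. Kolb, Quantum symmetric Kac--Moody pairs, {\it Adv. Math.} {\bf 267} (2014), 395--469.

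[KS] M. Kontsevich and Y. Soibelman, Affine structures and non-Archimedean analytic spaces, In: {\it The Unity of Mathematics}, Birkh\"auser (2006), 321--385.

[KY] S. Kolb and M. Yakimov, Symmetric pairs for Nichols algebras of diagonal type via star products, {\it Adv. Math.} {\bf 365} (2020).

[L1] G. Letzter, Quantum symmetric pairs and their zonal spherical functions, {\it Transform. Groups} {\bf 8} (2003), 261--292.

[L2] G. Letzter, Quantum zonal spherical functions and Macdonald polynomials, {\it Adv. Math.} {\bf 189} (2004), 88--147; arXiv:math/0210447.

[LNS] E. Langmann, M. Noumi, and J. Shiraishi, Basic properties of non-stationary Ruijsenaars functions, {\it SIGMA} {\bf 16} (2020), 105.

[Lu] G. Lusztig, {\it Introduction to Quantum Groups}, Birkh\"auser (1993).

[M] I.G. Macdonald, Orthogonal polynomials associated with root systems, {\it S\'em. Lothar. Combin.} {\bf 45} (2000/01).

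[Ma] S. Majid, Double-bosonization of braided groups and the construction of $U_q(\g)$, {\it Math. Proc. Cambridge Philos. Soc.} {\bf 125} (1999), 151--192.

[N] M. Noumi, Macdonald's symmetric polynomials as zonal spherical functions on some quantum homogeneous spaces, {\it Adv. Math.} {\bf 123} (1996), 16--77.

[NS] M. Noumi and J. Shiraishi, A direct approach to the bispectral problem for the Ruijsenaars--Macdonald $q$-difference operators, arXiv:1206.5364.

[OS] A. Okounkov and A. Smirnov, Quantum difference equation for Nakajima varieties, {\it Invent. Math.} {\bf 229} (2022), 1203--1299.

[R] D. Radford, The structure of Hopf algebras with a projection, {\it J. Algebra} {\bf 92} (1985), 322--347.

[Sc] P. Schl\"osser, Zonal spherical functions of quantum symmetric pairs, arXiv:2606.27901.

[Sh] J. Shiraishi, Affine screening operators, affine Laumon spaces, and conjectures concerning non-stationary Ruijsenaars functions, arXiv:1903.07495.

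[SR] J. Stokman and N. Reshetikhin, $N$-point spherical functions and asymptotic boundary KZB equations, arXiv:2002.02251.

[V] S. Viswanath, Kostka--Foulkes polynomials for symmetrizable Kac--Moody algebras, {\it S\'em. Lothar. Combin.} {\bf 58} (2008).

\end{document}
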